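\documentclass[12pt]{amsart}
\usepackage{times,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BH}{\mathbb H}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\hg}{\widehat g}

\begin{document}

\title[Positive Conformal Infinities]{Poincar\'e--Einstein Manifolds with Positive Conformal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed simply connected manifold of dimension at least $5$ has a conformal class of positive Yamabe type with a Poincar\'e--Einstein filling if and only if it bounds an oriented manifold and admits a metric of positive scalar curvature. The main tool is a bridge principle at infinity which performs surgeries of codimension at least $3$ on the conformal infinity and keeps it positive. It also yields such an Einstein metric on every compact $n$-manifold built from handles of index at most $n-3$.
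\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the topology of Poincar\'e--Einstein manifolds whose conformal infinity is {\em positive}, i.e.\ contains a metric of positive scalar curvature. Poincar\'e--Einstein metrics entered conformal geometry through the work of Fefferman and Graham \cite{FG}, and their perturbation theory was developed by Graham and Lee \cite{GL}, Biquard \cite{Bi} and Lee \cite{Le}. The positive case has a special place in the theory and in the AdS/CFT correspondence. Witten and Yau showed that positivity restricts the topology, and in particular forces the boundary to be connected \cite{WY}, \cite{CG}. Gursky and Han, and then Gursky, Han and Stolz, found positive conformal classes which cannot be filled by a given manifold \cite{GH}, \cite{GHS}.

In the opposite direction, one would like to know {\em which closed manifolds occur as positive conformal infinities}. The standard examples come from hyperbolic geometry or from an ansatz with symmetry, e.g.\ \cite{Bo}, \cite{CS}, and from their perturbations. Mazzeo and Pacard proved that boundary connected sums can be formed in this category, and that they preserve positivity \cite{MP}. They asked whether more general surgeries on the boundary are possible, and pointed out that their construction does not extend to them. For positive scalar curvature itself, the surgery theorem of Gromov--Lawson \cite{GrL} and Schoen--Yau \cite{SY} led to the classification of the simply connected manifolds carrying such metrics, which was completed by Stolz \cite{St}.

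We prove the corresponding surgery theorem for Poincar\'e--Einstein manifolds, and use it to answer the question for simply connected manifolds of dimension at least $5$.

\begin{thm}\label{main}
Let $M$ be a closed simply connected manifold of dimension at least $5$. Then $M$ is the boundary of a Poincar\'e--Einstein manifold with positive conformal infinity if and only if $M$ bounds a compact oriented manifold and admits a metric of positive scalar curvature.
\end{thm}

By \cite{GrL}, \cite{Hi} and \cite{St}, the condition says that the Stiefel--Whitney and Pontryagin numbers of $M$ vanish, and that the index invariant $\alpha(M)$ vanishes if $M$ is spin. It holds for all simply connected manifolds of dimension $6$ or $7$, including the exotic $7$-spheres. A homotopy sphere $\Sigma$ of dimension at least $5$ satisfies it exactly when $\alpha(\Sigma)=0$.

The plan of the proof is borrowed from the constructions of area minimizing surfaces and $H$-surfaces of arbitrary topology in $\BH^3$, due to Martin and White \cite{MW} and Coskunuzer \cite{Co}. There, the topology is built one handle at a time by attaching a thin bridge at infinity, and each new surface is shown to satisfy the hypothesis needed for the next bridge. In \cite{Co} that hypothesis is unique minimization. For us it is nondegeneracy together with positivity of the conformal infinity.

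A bridge of index $k\geq2$ carries an obvious asymptotically hyperbolic metric, but this metric is far from Einstein along the core of the bridge. We choose a circle action rotating the cross-section of the bridge, and shrink its orbits slowly at infinity. The interior then passes through a family of black hole metrics, from hyperbolic space towards the AdS soliton. This stretches the core so much that its curvature no longer matters. The difficulty is to shrink the circles without losing positivity. For index at most $n-3$, the circle action has fixed points on the boundary of every cross-section, and we can arrange the shrinking so that its leading contribution to the scalar curvature has the good sign. The same method lets us prescribe the interior.

\begin{thm}\label{second}
Let $n\geq4$. Any compact $n$-manifold built from handles of index at most $n-3$ carries a nondegenerate Poincar\'e--Einstein metric with positive conformal infinity.
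\end{thm}

The bound $n-3$ is sharp, since $T^{n-2}\times D^2$ has handles of index at most $n-2$ and its boundary is a torus.

Section 2 collects the known results that we need and introduces the black hole metrics. The bridge principle is proved in Section 3. Theorem \ref{main} is proved in Section 4, and Theorem \ref{second} in Section 5. Section 6 discusses the sources of the method and some open questions. The proofs of two analytic lemmas are given in the appendix.

\section{Preliminaries}

Throughout, $n\geq4$ and $d=n-2$. The letter $X$ denotes a compact $n$-manifold each of whose components has nonempty boundary, and $x$ is a boundary defining function. We write $\Delta=\tr\nabla^2$, and $I_g$ for the algebraic curvature tensor with constant sectional curvature $1$. Put
$$E(g)=\Ric_g+(n-1)g,\qquad L_g=\Delta_L+2(n-1)=\nabla^*\nabla-\cR_g .$$
Here $\Delta_L$ is the Lichnerowicz Laplacian on symmetric $2$-tensors, so that $\cR_gv=2\mathring{R}v-E\circ v-v\circ E$ with $\mathring Rg=\Ric_g$. Let $\lambda_g$ be the function giving the largest eigenvalue of $\cR_g$. In constant curvature $-1$ we have $\lambda_g=2$. Where $v\neq0$, setting $e=v/|v|$,
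\begin{equation}\label{kato}
(-\Delta-\lambda_g)|v|=\langle L_gv,e\rangle-|v|\,|\nabla e|^2-|v|\big(\lambda_g-\langle\cR_ge,e\rangle\big)\leq|L_gv|.
\end{equation}

\begin{defn}
{\bf i.} A metric $g$ on the interior of $X$ is {\em Poincar\'e--Einstein} if $E(g)=0$ and $x^2g$ extends to a $C^2$ metric on $X$ whose restriction to $\partial X$ is smooth. The conformal class of this restriction is the {\em conformal infinity}.

{\bf ii.} Such a metric is {\em nondegenerate} if $L_g$ has no $L^2$ kernel.

{\bf iii.} A smooth metric $g$ on the interior of $X$ is {\em admissible} if $|E(g)|=O(x^2)$ and $g=g'+g''$, where $x^2g'$ is a smooth metric on $X$ and $|\nabla^ig''|=O(x^3)$ for all $i$.
\end{defn}

\noindent{\bf Notation:} For a positive function $W$, the space $C^{i,1/2}_W$ has the norm $\sup_oW(o)^{-1}\|v\|_{C^{i,1/2}(B_1(o))}$. We write $C_\delta^{i,1/2}$ when $W=x^\delta$. {\em Bounded geometry} means a positive lower bound for the injectivity radius and bounds for all covariant derivatives of the curvature.

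\medskip

We begin with boundary regularity.

\begin{lem}\label{reg}\cite[Theorem A]{CDLS}
Let $g$ be Poincar\'e--Einstein, and let $\hg$ be a smooth metric in its conformal infinity. After a $C^1$ change of collar, which fixes the boundary and is smooth in the interior,
$$g=x^{-2}(dx^2+\hg_x),\qquad \hg_0=\hg .$$
The family $\hg_x$ is smooth up to $x=0$ if $n$ is even. If $n$ is odd, it is a smooth function of the boundary point, $x$ and $x^{n-1}\log x$.
\end{lem}

The Einstein equation gives $\partial_x\hg_x=0$ at $x=0$ \cite{GL}, and $g$ is admissible in the new collar. The change of collar does not affect the diffeomorphism type of $X$ relative to its boundary. For any metric $g=x^{-2}\bar g$ with $\bar g=dx^2+\hg_x$, the conformal change formula reads
\begin{equation}\label{conf}
\Rm_g+I_g=x^{-2}\Big(\Rm_{\bar g}+\frac{\partial_x\hg_x}{2x}\wedge\bar g\Big),
\end{equation}
where $\wedge$ is the Kulkarni--Nomizu product. The Ricci contraction of the left side is $E(g)$.

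An admissible metric is asymptotically hyperbolic of class $C^{2,\beta}$ for all $\beta<1$, so the following theorem of Lee applies to it.

\begin{lem}\label{lee}\cite[Theorem C, Proposition D]{Le}
Let $g$ be admissible and $0<\delta<n-1$. Then $L_g:C^{2,1/2}_\delta\to C^{0,1/2}_\delta$ is Fredholm of index zero, and its kernel is the $L^2$ kernel. The indicial map of $L_g$ on tensors of size $x^\delta$ is invertible.
\end{lem}

We use the Bianchi gauge. Let $\mathcal B_gv=\delta_gv+\frac12d\tr_gv$ and
$$\Phi_g(v)=E(g+v)+\delta^*_{g+v}\mathcal B_gv .$$
Then $\Phi_g(v)=E(g)+\frac12L_gv+Q_g(v)$, where $Q_g$ vanishes to second order in $(v,\nabla v,\nabla^2v)$.

\begin{lem}\label{gauge}\cite{Bi}, \cite[Section 2]{MP}
If $\Phi_g(v)=0$, $\Ric_{g+v}<0$, and $|\mathcal B_gv|\to0$ at infinity, then $E(g+v)=0$.
\end{lem}

Next we describe the local models. They are the Riemannian versions of the topological black holes \cite{Bir}. For $\kappa\in[-1,0]$ put
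$$r_\kappa=\frac{1+\sqrt{1-(d^2-1)\kappa}}{d+1},\quad \mu=r_\kappa^{d-1}(r_\kappa^2+\kappa),\quad V(r)=r^2+\kappa-\mu r^{1-d}.$$
Then $\frac2{d+1}\leq r_\kappa\leq1$, $V(r_\kappa)=0$ and $V'(r_\kappa)=2$. Also $\mu\geq0$, since $r_\kappa^2+\kappa=\frac{2r_\kappa(1-r_\kappa)}{d-1}$. Let $r=r(\kappa,\rho)$ solve $r_{\rho\rho}=\frac12V'(r)$ with $r=r_\kappa$ and $r_\rho=0$ at $\rho=0$. Let $a=r_\rho$, which equals $\sqrt V$ for $\rho\geq0$. Both functions are smooth in $(\kappa,\rho)$. The function $r$ is even in $\rho$, while $a$ is odd with $a_\rho=1$ at $\rho=0$. Integrating $d\rho=V^{-1/2}dr$ near $r=\infty$ gives the following.
\begin{itemize}
\item[$(*)$] With $x=e^{-\rho}$, the functions $xa$ and $xr$ are smooth and positive on $\{-1\leq\kappa\leq0,\ 0\leq x\leq e^{-1}\}$. At $x=0$ they are equal, and their $x$-derivatives vanish.
\end{itemize}

\begin{defn}
Let $(Y,h)$ be a Riemannian $d$-manifold and $\kappa:Y\to[-1,0]$ a smooth function. Using polar coordinates $(\rho,\phi)$ on $\BR^2$, define a smooth metric on $Y\times\BR^2$ by
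$$G(h,\kappa)=d\rho^2+a(\kappa,\rho)^2d\phi^2+r(\kappa,\rho)^2h .$$
If $\kappa$ is constant and $Y$ is the simply connected space form of curvature $\kappa$, we call this manifold $\cM_\kappa$.
\end{defn}

By $(*)$, the conformal infinity of $G(h,\kappa)$ at $\rho=\infty$ is $[h+d\phi^2]$. For $\kappa=-1$ we have $a=\sinh\rho$ and $r=\cosh\rho$, so $\cM_{-1}=\BH^n$. The manifold $\cM_0$ is the AdS soliton \cite{HM}. The curvature operator of $\cM_\kappa$ is diagonal in any orthonormal frame adapted to the product. With $\nu=\mu r^{-d-1}\in[0,1]$, the sectional curvatures of the $\BR^2$ factor, of the mixed planes, and of the planes tangent to $Y$ are respectively
\begin{equation}\label{sec}
-1+\tfrac{d(d-1)}2\nu,\qquad -1-\tfrac{d-1}2\nu,\qquad -1+\nu .
\end{equation}
In particular $E=0$ on $\cM_\kappa$. We write $\lambda(\kappa,\rho)$ for its function $\lambda_g$. The following lemma is proved in the appendix.

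\begin{lem}\label{liouville}
Let $\kappa\in[-1,0]$. If $Lv=0$ on $\cM_\kappa$ and $|v|\leq Cr^{-3/2}$, then $v=0$.
\end{lem}

For general $(h,\kappa)$, the distance from the models is measured by the function
$$\epsilon=\sum_{i=0}^1|\nabla^i(\Rm_h-\kappa I_h)|+\sum_{i=1}^3|\nabla^i\kappa|\qquad\text{on }Y.$$

\begin{lem}\label{slow}
Over any point where $\epsilon\leq1$, the metric $G=G(h,\kappa)$ satisfies
$$|E(G)|+|\nabla E(G)|\leq C\epsilon e^{-2\rho},\qquad|\lambda_G-\lambda(\kappa,\rho)|\leq C\epsilon,$$
with $C=C(n)$. If $h$ has bounded geometry and $\kappa$ has bounded derivatives, then $G$ has bounded geometry, with constants depending only on these bounds.
\end{lem}

\begin{proof}
In normal coordinates at $y\in Y$, the $3$-jet of $(h,\kappa)$ differs by $O(\epsilon)$ from the $3$-jet of the data of $\cM_{\kappa(y)}$. For $\rho\leq1$, use Cartesian coordinates on $\BR^2$. The curvature of $G$ and its first derivatives depend smoothly on these jets, and the estimates follow.

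For $\rho\geq1$, put $x=e^{-\rho}$. Then $G=x^{-2}(dx^2+\hg_x)$ with $\hg_x=(xa)^2d\phi^2+(xr)^2h$. By $(*)$, the components of the bracket in \eqref{conf} are smooth functions of $x\in[0,e^{-1}]$ and of the $2$-jet of $(h,\kappa)$. Hence they and their first derivatives differ from those of the model by $O(\epsilon)$. Taking norms with respect to $G$ produces the factor $x^2$. The last statement is read off in the same two coordinate systems.
\end{proof}

We also need a barrier for \eqref{kato}.

\begin{lem}\label{barrier}
There are constants $R,\epsilon_0>0$ and $\kappa_0\in(-1,0)$, depending only on $n$, with the following property. Let $\Sigma>0$ be a function on $Y$, and let $W=(\cosh\rho)^{-3/2}\Sigma$. Over any point where $\epsilon+|\nabla\log\Sigma|+|\nabla^2\log\Sigma|\leq\epsilon_0$, we have
$$(-\Delta_G-\lambda_G)W\geq\tfrac16W\qquad\text{outside }\{\rho\leq R,\ \kappa\geq\kappa_0\}.$$
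\end{lem}

\begin{proof}
Let $F=(\cosh\rho)^{-3/2}$. Then
$$\frac{\Delta_GW}W=\frac{F''}F+\Big(\frac{a_\rho}a+d\,\frac{r_\rho}r\Big)\frac{F'}F+\frac{\Delta_h\Sigma+\langle\nabla\log(ar^{d-2}),\nabla\Sigma\rangle_h}{r^2\Sigma}.$$
The last term is $O(\epsilon_0)$, uniformly in $\rho$. By Lemma \ref{slow}, $(-\Delta_G-\lambda_G)W/W=T(\kappa,\rho)+O(\epsilon_0)$ for a continuous function $T$ depending only on $n$. As $\rho\to\infty$, $T$ converges uniformly to $\frac32(d-\frac12)-2\geq\frac14$. Moreover,
$$T(-1,\rho)=\tfrac32\big(d-\tfrac12\big)\tanh^2\rho+3\cosh^{-2}\rho-2\geq\tfrac14 .$$
Hence $T\geq\frac15$ outside a set of the stated form, and it remains to take $\epsilon_0$ small.
\end{proof}

The last lemma of this section turns approximate solutions into exact ones. It is also proved in the appendix.

\begin{lem}\label{perturb}
Let $(X_j,g_j)$ be admissible, with uniformly bounded geometry. Let $W_j$ be smooth positive functions with $W_j+|\nabla\log W_j|\leq C$, and let $K_j$ be closed sets. Suppose that, for fixed $c>0$ and $0<p<1$:
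\begin{itemize}
\item[(A)] for each $j$ there is $C_j$ with $C_j^{-1}x^{3/2}\leq W_j\leq C_jx^p$;
\item[(B)] $\sup\,(|E(g_j)|+|\nabla E(g_j)|)/W_j\to0$;
\item[(C)] $(-\Delta-\lambda_{g_j})W_j\geq cW_j$ outside $K_j$;
\item[(D)] any sequence of points $o_j\in K_j$, with $j\to\infty$, has a subsequence along which $(g_j,o_j)$ converges smoothly and $W_j/W_j(o_j)$ converges locally uniformly to some $W_\infty$, and on the limit, $Lv=0$ and $|v|\leq W_\infty$ imply $v=0$.
\end{itemize}
Then for large $j$ there is a nondegenerate Poincar\'e--Einstein metric $g_j+v_j$ on $X_j$ with the same conformal infinity as $g_j$, and $\|v_j\|_{C^{2,1/2}}\to0$.
\end{lem}

\section{A Bridge Principle at Infinity for Positive Conformal Infinities}

Attaching a $k$-handle to $X$ along a framed sphere $N\cong S^{k-1}$ in $\partial X$ changes $\partial X$ by a surgery of codimension $n-k$. The next theorem covers all surgeries of codimension at least $3$. Its conclusion contains its hypotheses, so it can be iterated. The case $k=1$ goes back to \cite{MP}.

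\begin{thm}\label{bridge} {\em [A Bridge Principle at Infinity]}

Let $g$ be a nondegenerate Poincar\'e--Einstein metric on $X$ with positive conformal infinity. Let $X'$ be obtained from $X$ by attaching a $k$-handle along $N$, where $1\leq k\leq n-3$. Then $X'$ carries a nondegenerate Poincar\'e--Einstein metric $g'$ with positive conformal infinity.

Moreover, we can take $g'$ arbitrarily $C^2$-close to $g$ on a given compact subset of the interior of $X$, with the same conformal infinity as $g$ outside a given neighborhood of $N$.
\end{thm}

\begin{proof}
Let $M=\partial X$. Choose $\hg$ in the conformal infinity with $\scal_{\hg}>0$, and write $g$ as in Lemma \ref{reg}. Put $m=n-k-1\geq2$ and $q=m-1\geq1$.

The attaching map identifies a neighborhood of $N$ with $N\times\BR^q\times\BR^2$. Choose a $q$-sphere in $\BR^{q+1}\subset\BR^q\times\BR^2$ which contains a neighborhood of $0$ in $\BR^q$. Its product with $N$ is a closed framed submanifold $Z\subset M$ of codimension $2$ containing $N$. Make the framings orthonormal. Let $w\in\BR^2$ be Fermi coordinates about $Z$ in $M$, and let $z\in\BR^q$ be Fermi coordinates about $N$ in $Z$. Using $(z,w)$ changes the attaching map only by an isotopy. If $h_Z$ and $h_N$ are the induced metrics, then
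$$\hg=h_Z+|dw|^2+O(|w|),\qquad h_Z=h_N+|dz|^2+O(|z|).$$
Near $N$, define
$$s=\sqrt{x^2+|z|^2+|w|^2},\quad \gamma_N=h_N+|dz|^2+|dw|^2,\quad g_N=x^{-2}(dx^2+\gamma_N).$$
Then $g-g_N$ and all its covariant derivatives are $O(s)$. Fix $s_0>0$ such that these coordinates are valid on $\{s\leq s_0\}$.

The construction depends on one parameter $\ell\to0$, and we set
$$\varepsilon=\ell^{\,2+1/\ell}.$$
Constants are independent of $\ell$ unless we say otherwise. Fix smooth functions $\chi,\sigma,\Theta$ on $\BR$ as follows:
\begin{itemize}
\item $0\leq\chi\leq1$, with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$;
\item $0\leq\sigma'\leq1$, with $\sigma=\frac32$ on $(-\infty,1]$ and $\sigma(\tau)=\tau$ on $[2,\infty)$;
\item $\Theta''\geq0$, with $\Theta=0$ on $(-\infty,0]$ and $\Theta'=1$ on $[1,\infty)$.
\end{itemize}

\medskip
\noindent{\bf Step 1:} Construction of an approximate solution $g_\ell$ on $X'$.
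\medskip

Let $B=D^k\cup(N\times[0,s_0])$, with a fixed metric $h_B$ equal to $h_N+d\tau^2$ on the second piece. Define $S:B\to(0,\infty)$ by $S=\varepsilon\sigma(\tau/\varepsilon)$, extended as a constant over $D^k$. Then $|\nabla S|\leq1$ and $|\nabla^iS|\leq C_iS^{1-i}$.

Let $\BS^{m+1}_+$ be the closed hemisphere of unit vectors $(x',z',w')\in\BR\times\BR^q\times\BR^2$ with $x'\geq0$. Identify the part of $B\times\BS^{m+1}_+$ where $\tau\geq2\varepsilon$ with $\{2\varepsilon\leq s\leq s_0\}\subset X$, by setting $\tau=s$ and $(x',z',w')=(x,z,w)/s$. Gluing $B\times\BS_+^{m+1}$ to $X\setminus\{s<2\varepsilon\}$ in this way produces $X'$. On the overlap $S=s$.

On $B\times\BS^{m+1}_+$ put
$$\theta=\sqrt{x'^2+|w'|^2},\qquad\cosh\rho=\theta/x',\qquad\phi=\arg w'.$$
This identifies $\{x'>0\}$ with $Y\times\BR^2$, where $Y$ is the product of $B$ with the open hemisphere $\{(z',\theta)\in\BS^q:\theta>0\}$. Let
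$$h_1=\theta^{-2}\big(S^{-2}h_B+g_{\BS^q}\big).$$
The round metric on $\BS^{m+1}_+$ is $g_{\BS^q}+\theta^2g_{\BS^2}$, so
\begin{equation}\label{naive}
G(h_1,-1)=x'^{-2}\big(S^{-2}h_B+g_{\BS^{m+1}}\big).
\end{equation}
This metric is smoothly conformally compact, and it equals $g_N$ where $\tau\geq2\varepsilon$.

Now we shrink the $\phi$-circles. Define on $Y$
$$u=\log\frac{\ell\theta}S,\qquad\psi=-\ell\,\Theta(u),\qquad h=e^{-2\psi}h_1,\qquad\kappa=-e^{2\psi}.$$
The metric $G(h,\kappa)$ agrees with \eqref{naive} on $\{u\leq0\}$. This set contains $\{S\geq\ell\}$, and for fixed $\ell$ it contains all points where $\theta$ is small. Where $\theta>0$, the function $e^{-\rho}=x'/(\theta+|w'|)$ is a smooth defining function for the boundary. So $G(h,\kappa)$ is smoothly conformally compact by $(*)$. We set
$$g_\ell=\begin{cases}G(h,\kappa)&\text{on }\{S\leq2\ell\},\\ g_N+\chi(s/\ell)(g-g_N)&\text{on }\{2\ell\leq s\leq3\ell\},\\ g&\text{elsewhere.}\end{cases}$$
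Its conformal infinity is represented by the smooth metric $\gamma$ given by
$$\gamma=h_B+S^2\big(g_{\BS^q}+e^{2\psi}\theta^2d\phi^2\big)\qquad\text{on }\{S\leq2\ell\},$$
by $\gamma_N+\chi(s/\ell)(\hg-\gamma_N)$ on $\{2\ell\leq s\leq3\ell\}$, and by $\hg$ elsewhere.

\medskip
\noindent{\bf Step 2:} For small $\ell$, the class $[\gamma]$ is positive.
\medskip

Let $\cL_\gamma=-c_n\Delta_\gamma+\scal_\gamma$ be the conformal Laplacian, where $c_n=\frac{4(n-2)}{n-3}$. It suffices to find $U>0$ with $\cL_\gamma U>0$, for then $U^{4/(n-3)}\gamma$ has positive scalar curvature. Put
$$\beta=\frac{2m}{c_n},\qquad U_1=S^{-\beta}.$$
Since $m\geq2$, we have $0<\beta<\frac m2\leq m-1$.

First consider the metric $\gamma_1=h_B+S^2g_{\BS^m}$, which is obtained by setting $\psi=0$. By the warped product formulas,
\begin{align*}
\scal_{\gamma_1}&=\scal_{h_B}+m(m-1)\frac{1-|\nabla S|^2}{S^2}-2m\frac{\Delta_BS}S,\\
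-\frac{\Delta_{\gamma_1}U_1}{U_1}&=\beta\frac{\Delta_BS}S+\beta(m-1-\beta)\frac{|\nabla S|^2}{S^2}.
\end{align*}
The choice of $\beta$ cancels the terms containing $\Delta_BS$. Hence, for some $c_0>0$,
\begin{equation}\label{gl}
\begin{split}
\frac{\cL_{\gamma_1}U_1}{U_1}&=\scal_{h_B}+\frac{m(m-1)(1-|\nabla S|^2)+2m(m-1-\beta)|\nabla S|^2}{S^2}\\
&\geq\frac{c_0}{S^2}-C.
\end{split}
\end{equation}

Next we estimate the effect of $\psi$ on $\{S\leq2\ell\}$. Let $\bar h=h_B+S^2g_{\BS^q}$ and $f=S\theta$, so that
$$\gamma_1=\bar h+f^2d\phi^2,\qquad\gamma=\bar h+e^{2\psi}f^2d\phi^2 .$$
With derivatives taken with respect to $\bar h$,
\begin{align*}
\scal_\gamma-\scal_{\gamma_1}&=-2\big(\Delta\psi+|\nabla\psi|^2+2\langle\nabla\psi,\nabla\log f\rangle\big),\\
\Delta_\gamma U_1-\Delta_{\gamma_1}U_1&=\langle\nabla\psi,\nabla U_1\rangle .
\end{align*}
The gradients of $\theta$ and $S$ are orthogonal. On $\BS^q$ we have $|\nabla\theta|^2=1-\theta^2$ and $\Delta\theta=-q\theta$. Therefore, up to errors $O(S^{-2})$,
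$$|\nabla u|^2=f^{-2},\qquad\Delta u=-f^{-2},\qquad\langle\nabla u,\nabla\log f\rangle=f^{-2}.$$
Substituting $\psi=-\ell\Theta(u)$ gives
\begin{equation}\label{sign}
\scal_\gamma-\scal_{\gamma_1}=\frac{2\ell\,(\Theta'+\Theta''-\ell\,\Theta'^2)}{f^2}+O(\ell S^{-2})\geq-C\ell S^{-2},
\end{equation}
because $0\leq\Theta'\leq1$ and $\Theta''\geq0$. Also $\langle\nabla\psi,\nabla U_1\rangle=O(\ell S^{-2})U_1$, since $U_1$ depends only on the point of $B$.

On $\{2\ell\leq s\leq s_0\}$ we have $\gamma_1=\gamma_N$ and $|\partial^i(\gamma-\gamma_N)|\leq Cs^{1-i}$ for $i\leq2$. So there $\cL_\gamma U_1-\cL_{\gamma_1}U_1=O(s^{-1})U_1$. Combining this with \eqref{gl} and \eqref{sign}, we find $s_1>0$ such that, for all small $\ell$,
\begin{equation}\label{local}
\cL_\gamma U_1\geq\tfrac12c_0S^{-\beta-2}\qquad\text{on }\{S\leq s_1\}.
\end{equation}

Extend $U_1$ from $\{S\leq s_1\}$ to a smooth positive function on $\partial X'$, using an extension which does not depend on $\ell$. As $\scal_{\hg}>0$, we can fix $t>0$ such that $\cL_{\hg}(1+tU_1)>0$ outside $\{S<s_1\}$. For $s_2<s_1/3$ and $3\ell\leq2s_2$, let
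$$U=tU_1+\chi(S/s_2),$$
where the last term is extended by $1$. By \eqref{local} and the choice of $t$, we have $\cL_\gamma U>0$ except possibly on $\{2s_2\leq s\leq3s_2\}$. On that set
$$\cL_\gamma U\geq\tfrac12c_0t(3s_2)^{-\beta-2}-Cs_2^{-2},$$
which is positive once $s_2$ is fixed small enough. This proves Step 2.

\medskip
\noindent{\bf Step 3:} The metrics $g_\ell$ are almost Einstein.
\medskip

The metrics $S^{-2}h_B$ have uniformly bounded geometry, and $\log S$ has bounded derivatives with respect to them. The metric $h_1$ is the warped product of $\BH^q$ and $(B,S^{-2}h_B)$ with warping function $\theta^{-1}$, which is the hyperbolic cosine of the distance to a point of $\BH^q$. So $h_1$ has uniformly bounded geometry, and all derivatives of positive order of $\log\theta$, $\log S$ and $u$ are bounded with respect to it. Those of $\psi$ are $O(\ell)$, and they vanish where $u\leq0$. Since $\psi\leq0$, the same statements hold for $h$. By Lemma \ref{slow}, the metrics $g_\ell$ have uniformly bounded geometry.

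In this warped product, only the planes tangent to $B$ can have curvature different from $-1$. If such a plane has curvature $K_B$ for $S^{-2}h_B$, its curvature for $h_1$ is $-1+\theta^2(K_B+1)$. Where $S\geq2\varepsilon$, we have $S^{-2}h_B=s^{-2}(ds^2+h_N)$, and so $K_B+1=O(S^2)$. Put $b=S^2$ on $\{S\geq2\varepsilon\}$ and $b=1$ elsewhere. Then $\Rm_{h_1}+I_{h_1}$ and its derivatives are $O(\theta^2b)$. After the conformal change $h=e^{-2\psi}h_1$, we get
\begin{equation}\label{eps}
\epsilon\leq Ce^{2\psi}\big(\theta^2b+\ell\,\mathbf 1_{\{u\geq0\}}\big).
\end{equation}
The same bound holds for the higher derivatives of $\Rm_h-\kappa I_h$ and $\kappa$.

We claim that
\begin{equation}\label{eps2}
\epsilon\leq C\ell\min(1,e^u)\qquad\text{on }\{S\leq2\ell\}.
\end{equation}
On this set $\theta\leq2\min(1,e^u)$. So the claim follows at once from \eqref{eps} if $S\geq2\varepsilon$ or $\theta\leq\ell$. In the remaining case,
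$$e^u\geq\frac{\ell^2}{2\varepsilon}=\frac12\ell^{-1/\ell}\geq1 .$$
Since $\Theta(u)\geq u-1$, this gives $e^\psi\leq C\ell$, and \eqref{eps2} follows again.

On $\{2\ell\leq s\leq3\ell\}$, the metric $x^2g_\ell$ has the form $dx^2+\hg'_x$ with $\hg'_x=\gamma_N+\chi(s/\ell)(\hg_x-\gamma_N)$. Its curvature is $O(\ell^{-1})$. The tensor $x^{-1}\partial_x\hg'_x$ is also $O(\ell^{-1})$, because $x^{-1}\partial_xs=s^{-1}$ and $x^{-1}\partial_x\hg_x$ is bounded. Applying $x\partial_x$, or $x$ times a tangential derivative, preserves these bounds. So \eqref{conf} gives
\begin{equation}\label{trans}
|E(g_\ell)|+|\nabla E(g_\ell)|\leq Cx^2/\ell\qquad\text{on }\{2\ell\leq s\leq3\ell\}.
\end{equation}
Outside $\{S\leq3\ell\}$ we have $E(g_\ell)=0$. Finally, for fixed $\ell$, \eqref{eps} gives $\epsilon=O(\theta^2)$, so $|E(g_\ell)|=O(x'^2)$ on the handle by Lemma \ref{slow}. Hence $g_\ell$ is admissible.

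\medskip
\noindent{\bf Step 4:} For small $\ell$, the metric $g_\ell$ can be perturbed to an Einstein metric.
\medskip

Let $\xi$ be a smooth positive function on $X\setminus Z$ which equals $\sqrt{x^2+|w|^2}$ near $Z$. Shrinking $s_0$ if necessary, we have $\xi=S\theta$ and $\cosh\rho=\xi/x$ on the overlap in Step 1.

Define $\Lambda$ on $Y$ by $\Lambda=\ell e^u/(1+e^u)$ for $S\leq\ell$, and by $\Lambda=\xi$ for $S\geq2\ell$. On $\{\ell\leq S\leq2\ell\}$ these two expressions are uniformly comparable, and we interpolate between their logarithms with a fixed cutoff function of $S/\ell$. Then $\log\Lambda$ has uniformly bounded derivatives with respect to $h$, and $\Lambda$ is uniformly comparable to $\ell\min(1,e^u)$ on $\{S\leq3\ell\}$. For a small $p>0$, put
$$W_\ell=\begin{cases}(\cosh\rho)^{-3/2}\Lambda^p&\text{on }\{S\leq2\ell\},\\ W:=(x/\xi)^{3/2}\xi^p&\text{elsewhere.}\end{cases}$$
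This function is smooth, and $W_\ell+|\nabla\log W_\ell|\leq C$. We check the hypotheses of Lemma \ref{perturb} along any sequence $\ell\to0$.

(A) On the old part of $X'$ this follows from $x\leq C\xi\leq C'$. On the handle it follows from $x'=\theta/\cosh\rho$, since $\Lambda$ is comparable to $\theta$ for fixed $\ell$.

(B) By Lemma \ref{slow}, \eqref{eps2} and \eqref{trans}, on $\{S\leq3\ell\}$ we have
$$|E(g_\ell)|+|\nabla E(g_\ell)|\leq C\Lambda(\cosh\rho)^{-2}\leq C\ell^{1-p}W_\ell .$$

(C) Fix $p$ so small that Lemma \ref{barrier} applies to $\Sigma=\Lambda^p$ for all small $\ell$. It gives (C) on $\{S\leq2\ell\}$ outside the set
$$K'_\ell=\{S\leq2\ell,\ \rho\leq R,\ \kappa\geq\kappa_0\}.$$
On the rest of $X'$, the tensor $g_\ell-g$ and its derivatives are $O(\ell)$. So it is enough to show that $(-\Delta_g-\lambda_g)W\geq\frac17W$ outside a compact subset $K$ of the interior of $X$.

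Near $Z$, the metric $g$ differs by $O(\xi)$, with derivatives, from
$$x^{-2}(dx^2+|dw|^2+h_Z)=G\big(\xi^{-2}(d\xi^2+h_Z),-1\big),\qquad\cosh\rho=\xi/x .$$
For this metric $\epsilon=O(\xi^2)$. With $p$ small, Lemma \ref{barrier} applies to $\Sigma=\xi^p$, and gives the inequality on some set $\{\xi\leq\xi_0\}$. On $\{\xi\geq\xi_0\}$, the function $W$ is $x^{3/2}$ times a smooth positive function. So as $x\to0$, the quotient $(-\Delta_g-\lambda_g)W/W$ tends to $\frac32(d-\frac12)-2\geq\frac14$. Thus (C) holds with $K_\ell=K\cup K'_\ell$ and $c=\frac18$.

(D) If $o_\ell\in K$, the limit is a component of $(X,g)$, and $W_\infty$ is a multiple of $W\leq Cx^p$. A solution with $|v|\leq W_\infty$ lies in $C^{2,1/2}_p$ by Schauder estimates. It vanishes by Lemma \ref{lee}, because $g$ is nondegenerate.

Suppose that $o_\ell\in K'_\ell$ lies over $y_\ell\in Y$. The inequality $\kappa(y_\ell)\geq\kappa_0$ forces $u(y_\ell)\geq c'/\ell$ for some $c'>0$. As $|\nabla u|_h\leq C$, the set $\{u>0\}$ contains $h$-balls about $y_\ell$ with radii tending to infinity. On these balls $\epsilon\to0$ and $\Lambda$ is uniformly comparable to $\ell$. So a subsequence of $(Y,h,y_\ell)$ converges to a complete manifold of constant curvature $\kappa_\infty=\lim\kappa(y_\ell)$. The limit of $(g_\ell,o_\ell)$ is then a quotient of $\cM_{\kappa_\infty}$, and $W_\infty\leq Cr^{-3/2}$. We lift $v$ to $\cM_{\kappa_\infty}$ and apply Lemma \ref{liouville}.

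\medskip

Lemma \ref{perturb} now gives a nondegenerate Poincar\'e--Einstein metric $g'$ with conformal infinity $[\gamma]$, which is positive by Step 2. The last assertion of the theorem holds because $g_\ell=g$ outside $\{S\leq3\ell\}$.
\end{proof}

\begin{rmk}
The function $f$ vanishes on the fixed set of the circle action, so the term $f^{-2}$ in \eqref{sign} is not controlled by $S^{-2}$. Slow variation of $\psi$ alone would therefore not preserve positivity. What matters is the sign of this term, which comes from the monotonicity and convexity of $\Theta$.
\end{rmk}

\section{The Construction of Fillings for Simply Connected Manifolds}

To prove Theorem \ref{main}, we start from a simple Poincar\'e--Einstein manifold and attach the bridges prescribed by a cobordism. Call a compact manifold {\em positively Einstein} if it carries a nondegenerate Poincar\'e--Einstein metric with positive conformal infinity. The empty manifold is allowed.

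\begin{lem}\label{iterate}
If $X$ is positively Einstein, then so is any manifold obtained from it by attaching finitely many handles of index at most $n-3$.
\end{lem}

\begin{proof}
A $0$-handle is a disjoint copy of $\BH^n=\cM_{-1}$, whose conformal infinity is round. It is nondegenerate by Lemmas \ref{lee} and \ref{liouville}, since a defining function of the ball is at most $Cr^{-1}$. For the other handles, apply Theorem \ref{bridge} repeatedly.
\end{proof}

Some spin manifolds bound an oriented manifold but no spin manifold. For these we need other starting points.

\begin{lem}\label{seed}
If $Y$ is a closed $(n-2)$-manifold with a metric $h_Y$ of positive scalar curvature, then $Y\times D^2$ is positively Einstein.
\end{lem}

\begin{proof}
Let $g_j=G(j^2h_Y,0)$, $W_j=(\cosh\rho)^{-3/2}$ and $K_j=\{\rho\leq R\}$. Here $\epsilon=O(j^{-2})$. Hypothesis (A) of Lemma \ref{perturb} is clear, while (B) and (C) follow from Lemmas \ref{slow} and \ref{barrier}. Every limit in (D) is $\cM_0$, so Lemma \ref{liouville} applies. The conformal infinity $[j^2h_Y+d\phi^2]$ is positive.
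\end{proof}

The topological input is the following theorem of Wall.

\begin{lem}\label{wall}\cite[Theorem 3]{Wa}
Let $P$ be a compact connected cobordism of dimension $n\geq6$ from $M_0$ to $M$, where $M_0$ may be empty. If $(P,M)$ is $2$-connected, then $P$ is obtained from $M\times[0,1]$ by attaching handles of index at least $3$. Dually, it is obtained from $M_0\times[0,1]$ by attaching handles of index at most $n-3$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\dim M=n-1\geq5$. Suppose first that $M=\partial X$ is a positive conformal infinity. Then $M$ has a metric of positive scalar curvature. If $X$ were not orientable, its orientation cover would be a connected Poincar\'e--Einstein manifold with two positive boundary components. This contradicts the Witten--Yau theorem \cite{WY}, \cite{CG}.

Conversely, suppose that $M$ bounds an oriented manifold and has a metric of positive scalar curvature. We use the standard surgeries of \cite{GrL}. As $n\geq6$, surgeries in the interior make an oriented $n$-dimensional cobordism $P$ connected and simply connected, with $w_2:\pi_2(P)\to\BZ/2$ injective. If $P$ is spin, they can be chosen to keep it spin, and then $P$ becomes $2$-connected.

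\medskip
\noindent{\bf Case 1:} $M$ is not spin.
\medskip

Choose $P$ as above with $\partial P=M$. Since $M$ is simply connected, $w_2$ is nonzero on $\pi_2(M)$. Hence $\pi_2(M)\to\pi_2(P)$ is onto, and $(P,M)$ is $2$-connected. By Lemmas \ref{wall} and \ref{iterate}, $P$ is positively Einstein.

\medskip
\noindent{\bf Case 2:} $M$ is spin, and bounds a spin manifold.
\medskip

We can take $M=\partial P$ with $P$ $2$-connected. Then $(P,M)$ is $2$-connected, and we conclude as in Case 1.

\medskip
\noindent{\bf Case 3:} $M$ is spin, and bounds no spin manifold.
\medskip

Let $\eta\in\Omega_1^{\rm Spin}$ be the class of the nonbounding circle, so that $2\eta=0$. By the theorem of Anderson, Brown and Peterson (\cite{ABP}, see also \cite[Chapter XI]{Sto}), the kernel of $\Omega^{\rm Spin}_*\to\Omega_*^{\rm SO}$ is the ideal generated by $\eta$, and it lies in degrees congruent to $1$ or $2$ modulo $8$. Thus $[M]=\eta[Y]$, where $\dim Y$ is $8i$ or $8i+1$ with $i\geq1$. The invariant $\alpha:\Omega_*^{\rm Spin}\to KO_*$ is a ring homomorphism, and $\alpha(M)=0$ by \cite{Hi}. Hence $\alpha(\eta)\alpha(Y)=0$.

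We can arrange that $\alpha(Y)=0$. If $\dim Y=8i+1$, this is automatic, because multiplication by $\alpha(\eta)$ is injective on $KO_{8i+1}$. If $\dim Y=8i$, then $\widehat A(Y)$ is even. Let $J$ be a spin $8$-manifold with $\widehat A(J)=1$, and replace $[Y]$ by $[Y]-\widehat A(Y)[J]^i$. This makes $\alpha(Y)=0$ and does not change $\eta[Y]$.

After surgery, $Y$ is connected and simply connected. By Stolz's theorem \cite{St}, such a spin manifold of dimension at least $5$ with $\alpha=0$ has a metric of positive scalar curvature. So $Y\times D^2$ is positively Einstein by Lemma \ref{seed}.

Give its boundary $Y\times S^1$ the spin structure representing $\eta[Y]$. This structure need not extend over $Y\times D^2$. There is a $2$-connected spin cobordism $P$ from $Y\times S^1$ to $M$, and $(P,M)$ is $2$-connected. By Lemmas \ref{wall} and \ref{iterate}, the manifold $(Y\times D^2)\cup P$ is positively Einstein, and its boundary is $M$.
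\end{proof}

\begin{rmk}
These fillings are nondegenerate. By \cite[Theorem A]{Le}, all nearby conformal classes can be filled as well. So the manifolds in Theorem \ref{main} carry a nonempty open set of fillable positive conformal classes.
\end{rmk}

\section{Fillings with Prescribed Topology}

We now fix the interior instead of the boundary.

\begin{proof}[Proof of Theorem \ref{second}]
Apply Lemma \ref{iterate}, starting from the empty manifold.
\end{proof}

\begin{cor}
The following manifolds carry nondegenerate Poincar\'e--Einstein metrics with positive conformal infinity:
\begin{enumerate}
\item every compact connected manifold $X$ of dimension at least $6$ for which $(X,\partial X)$ is $2$-connected;
\item the disk bundle of every vector bundle of rank at least $3$ over a closed manifold of positive dimension;
\item for every $n\geq5$ and every finitely presented group $\pi$, some compact $n$-manifold with fundamental group $\pi$.
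\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Lemma \ref{wall}. In (2), a handle decomposition of the base gives one of the disk bundle with the same indices. In (3), a presentation of $\pi$ gives a handlebody with handles of index at most $2$.
\end{proof}

\section{Final Remarks}

We took from \cite{MW} and \cite{Co} the idea of realizing a topological type by a sequence of bridges at infinity, while keeping a property which allows the next bridge to be attached. The uniqueness argument of \cite{Co} relies on the disjointness of minimizers, which we cannot use for Einstein metrics. Lemma \ref{perturb} takes its place. In this respect our argument is closer to the $L^\infty$ stability of \cite{MW}.

Several other ingredients have precedents. The metric $\gamma_1$ in Step 2 is a conformal version of the neck of \cite{GrL} and \cite{SY}. Shrinking the orbits of a circle action while keeping positive scalar curvature appears in \cite{BB} and \cite{Wi}. Black hole metrics were used as codimension two models in Einstein gluing by Anderson \cite{An} and by Fine and Premoselli \cite{FP}, and their nondegeneracy for compact horizons is studied in \cite{CDK}. Letting their parameters vary slowly is familiar from the fluid/gravity correspondence \cite{BHMR}. The weighted maximum principle for $L_g$ is that of \cite{GL}, and the perturbation scheme is the usual one, as in \cite{Bi}, \cite{Le} and \cite{MP}.

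Our theorems do not prescribe the conformal class. For a fixed interior this would be impossible in general, by \cite{GH} and \cite{GHS}. It would be interesting to know which path components of the space of positive scalar curvature metrics on a given manifold contain a metric with a Poincar\'e--Einstein filling.

Theorem \ref{bridge} holds for any fundamental group and for all $n\geq4$. The restrictions in Theorem \ref{main} come from the cobordism arguments. We do not obtain a classification for boundaries which are not simply connected, or which have dimension $3$ or $4$. We also do not characterize the possible interiors. Lemma \ref{seed} shows that handles of index $n-2$ do occur in some of them.

\section{Appendix: Black Holes and the Perturbation Lemma}

Here we prove Lemmas \ref{liouville} and \ref{perturb}.

\begin{proof}[Proof of Lemma \ref{liouville}]
We first compute $\lambda$. Let $K_{ij}$ be the sectional curvatures \eqref{sec} in an adapted frame whose first two vectors are tangent to $\BR^2$. On off-diagonal tensors, $\mathring R$ has the eigenvalues $-K_{ij}$. Traceless diagonal tensors supported in one of the two factors give eigenvalues from the same list. The metric has eigenvalue $-(d+1)$. The remaining eigenvector is ${\rm diag}(d,d,-2,\dots,-2)$, with eigenvalue
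$$K_{12}-2K_{13}=1+\tfrac12(d-1)(d+2)\nu .$$
This is the largest one, since $\nu\geq0$. Hence $\lambda=2+(d-1)(d+2)\nu$.

Let $\mathcal P=-\Delta-\lambda$. A function $F(r)$ has $\Delta F=r^{-d}(r^dVF')'$, so
$$-\Delta r^{-\delta}=\delta\big[(d+1-\delta)+\kappa(d-1-\delta)r^{-2}+\delta\nu\big]r^{-\delta}.$$
Taking $\delta=d$, we find
\begin{equation}\label{super}
\mathcal Pr^{-d}=\big[(d-2)(1-\nu)-d\kappa r^{-2}\big]r^{-d}\geq0 .
\end{equation}
Taking $\delta=\frac54$, and using $\frac54(d-\frac14)>2$, we find $r_1>1$ such that $\mathcal Pr^{-5/4}>0$ for $r\geq r_1$. By \eqref{kato}, every solution satisfies $\mathcal P|v|\leq0$ where $v\neq0$.

The isometries of the space form act on $\cM_\kappa$, preserving $r$, and the action is cocompact on each set $\{r\leq{\rm const}\}$. By elliptic estimates, any sequence of translates of $v$ has a subsequence converging to a solution with the same bound.

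\medskip
\noindent{\bf Claim:} $|v|\leq Ar^{-d}$ everywhere, where $A=\sup_{r\leq r_1}r^d|v|$.
\medskip

For $t>0$, let $F_t=r^{-d}+tr^{-5/4}$ and $A_t=\sup|v|/F_t$. The quotient tends to $0$ uniformly as $r\to\infty$. Suppose that $A_t>A$. Translating and passing to a limit, we get a solution $v'$ with $|v'|\leq A_tF_t$, and with equality at a point where $r\geq r_1$. At that point $A_tF_t-|v'|$ has a zero minimum, so $\mathcal P(A_tF_t-|v'|)\leq0$. But $\mathcal PF_t>0$ and $\mathcal P|v'|\leq0$ there, a contradiction. So $A_t\leq A$, and the claim follows by letting $t\to0$.

\medskip

Suppose that $A>0$. Translating again, we get a solution $v'$ with $|v'|\leq Ar^{-d}$ and with equality at some point. By \eqref{super} and the strong maximum principle, the set where equality holds is open. It is also closed, so $|v'|=Ar^{-d}$ everywhere. Then $\mathcal P|v'|\geq0$, and \eqref{kato} shows that $e=v'/|v'|$ is parallel, with $\langle\cR e,e\rangle=\lambda>0$.

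If $e$ had two distinct eigenvalues, there would be a plane of zero curvature at every point. This is impossible, since the curvature tends to $-1$ as $r\to\infty$. So $e$ is a multiple of the metric, and $\langle\cR e,e\rangle=-2(d+1)<0$. This contradiction shows that $A=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{perturb}]
We drop the index $j$ when possible, and write $\|\cdot\|_i$ for the norm of $C^{i,1/2}_{W_j}$.

\medskip
\noindent{\bf Step 1:} For large $j$, $\|v\|_2\leq C\|Lv\|_0$ for all $v\in C^{2,1/2}_{W_j}$, with $C$ independent of $j$.
\medskip

The Schauder estimates are uniform in $j$, so it suffices to bound the supremum of $\omega=|v|/W$. Suppose that $\sup\omega>\sup_K\omega$. The Omori--Yau maximum principle \cite{Ya}, applied to $\omega^2$, gives points outside $K$ along which $\omega\to\sup\omega$, $|\nabla\omega|\to0$ and $\limsup\Delta\omega\leq0$. At these points, \eqref{kato} and (C) give
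$$c\,\omega\leq\frac{|Lv|}W+\Delta\omega+2\langle\nabla\omega,\nabla\log W\rangle .$$
Thus in all cases
$$\sup\omega\leq\max\big(\sup\nolimits_K\omega,\ c^{-1}\|Lv\|_0\big).$$

If the estimate fails, then along a subsequence there are $v_j$ with $\sup|v_j|/W_j=1$ and $\|Lv_j\|_0\to0$. By the last inequality, there are $o_j\in K_j$ with $|v_j(o_j)|\geq\frac12W_j(o_j)$. A subsequence of $v_j/W_j(o_j)$ converges locally in $C^2$ to a nonzero solution with $|v|\leq W_\infty$. This contradicts (D).

\medskip
\noindent{\bf Step 2:} For large $j$, the equation $\Phi_{g_j}(v)=0$ has a small solution.
\medskip

By (A), $C^{2,1/2}_{3/2}\subset C^{2,1/2}_W$, so $L$ is injective on $C^{2,1/2}_{3/2}$. By Lemma \ref{lee}, it is an isomorphism for every weight $\delta\in(0,n-1)$. Given $f\in C^{0,1/2}_W$, multiply it by an exhausting sequence of compactly supported cutoff functions with uniformly bounded derivatives, and solve in $C^{2,1/2}_{3/2}$. By Step 1, a subsequence of the solutions converges to a solution of $Lv=f$ with $\|v\|_2\leq C\|f\|_0$. So $L$ has a uniformly bounded inverse on the spaces with weight $W_j$.

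Since $W_j\leq C$, for small $v$ and $v'$ we have
$$\|Q(v)-Q(v')\|_0\leq C(\|v\|_2+\|v'\|_2)\|v-v'\|_2 .$$
By (B), the map $v\mapsto-2L^{-1}(E(g_j)+Q(v))$ is a contraction of a small ball, and its fixed point $v_j$ satisfies $\|v_j\|_2\to0$. The tensor $v_j$ is smooth in the interior by elliptic regularity, and it lies in $C^{2,1/2}_p$ by (A). For large $j$ the Ricci curvature of $g_j+v_j$ is negative. So $g_j+v_j$ is Einstein by Lemma \ref{gauge}.

\medskip
\noindent{\bf Step 3:} The metric $g_j+v_j$ is Poincar\'e--Einstein and nondegenerate.
\medskip

Fix $j$. Admissibility gives $E(g_j)=E_0+E_1$, where $E_0$ is a smooth tensor on the compact manifold $X_j$ and $E_1\in C^{0,1/2}_3$. Note that a smooth tensor on $X_j$ has norm $O(x^2)$. If $v_j\in C^{2,1/2}_\delta$, then
$$Lv_j=-2E(g_j)-2Q(v_j)\in C^{0,1/2}_{\min(2,2\delta)} .$$
As $L$ is an isomorphism for all weights in $(0,n-1)$, finitely many repetitions give $v_j\in C^{2,1/2}_2$.

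Since $2<n-1$, the indicial map at this weight is invertible. So there is a smooth tensor $v^0$ on $X_j$ with $Lv^0+2E_0\in C^{0,1/2}_3$. Then $L(v_j-v^0)\in C^{0,1/2}_{5/2}$, and hence $v_j-v^0\in C^{2,1/2}_{5/2}$. It follows that $x^2v_j$ is $C^2$ on $X_j$ and vanishes on the boundary. Thus $g_j+v_j$ is Poincar\'e--Einstein, with the conformal infinity of $g_j$.

Finally, $L_{g_j+v_j}-L_{g_j}$ tends to zero as an operator from $C^{2,1/2}_{W_j}$ to $C^{0,1/2}_{W_j}$. By Step 1, for large $j$ the operator $L_{g_j+v_j}$ is injective on $C^{2,1/2}_{W_j}$, and so on $C^{2,1/2}_{3/2}$. By Lemmas \ref{reg} and \ref{lee}, it has no $L^2$ kernel.
\end{proof}

\end{document}
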